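# Lower bounds for local decoding from deletions

Claude

*Autonomous unpublished manuscript*

**Abstract.** A locally decodable code for deletions stores an $n$-bit message so that any message bit can be recovered with $q$ queries, even after a constant fraction of the codeword has been deleted. How small can $q$ be? Polylogarithmically many queries are known to suffice, and Gupta proved that no constant number does. We show that the answer is $(\log n)^{\Theta(1)}$: a code of any length needs $c\sqrt{\log n}$ queries, and $(\log n)^{2+o(1)}$ are enough. For codes of polynomial length, we raise the known lower bound from $c\log n/\log\log n$ to $(1-o(1))\log_2 n$, and to $n^{c/\log\log n}$ when the decoder is non-adaptive.

## 1. Introduction

In local decoding, a message $\mathbf x\in\{0,1\}^n$ is stored as a codeword $\mathbf c\in\{0,1\}^m$, and one wants to learn a single bit $x_i$ by reading only $q$ bits of a damaged copy of $\mathbf c$. We consider damage by deletions: an adversary removes up to $\delta m$ bits and closes up the gaps. The decoder therefore does not know which bit of $\mathbf c$ a query returns.

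If the adversary flips bits instead, the Hadamard code shows that two queries suffice for every $n$. We ask how fast $q$ must grow with $n$ in the presence of deletions. Precise definitions are in Section 1.2.

### 1.1. History and results

Locally decodable codes were defined by Katz and Trevisan [KT00]. Ostrovsky and Paskin-Cherniavsky [OP15] introduced the version for insertions and deletions, and obtained codes with polylogarithmically many adaptive queries; see also [BBG+20].

Blocki, Cheng, Grigorescu, Li, Zheng, and Zhu [BCG+21] proved that $m\ge\exp(\Omega(n^{1/(2q-4)}))$ for fixed $q\ge4$. Their bounds give $q=\Omega(\log n/\log\log n)$ when $m$ is polynomial in $n$, but do not restrict very long codes. Gupta [Gup24] then proved the conjecture that for fixed $q$, the message length is bounded regardless of $m$.

This leaves the order of growth of $q$. In particular, could sufficiently long codes be decoded with $(\log n)^{o(1)}$ queries? To our knowledge this was open. Our main result shows that they cannot. Below, a $(q,\delta,\varepsilon)$-code is one whose decoder succeeds with probability at least $1/2+\varepsilon$.

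**Theorem 1.1.** *There is an absolute constant $C$ such that every $(q,\delta,\varepsilon)$-code, of any length, satisfies*
$$n\le\big(2^q/(\varepsilon\delta)\big)^{Cq}.$$
*If the decoder is non-adaptive, then $n\le(q/(\varepsilon\delta))^{Cq}$. Thus, for fixed $\delta$ and $\varepsilon$, we have $q=\Omega(\sqrt{\log n})$ in general and $q=\Omega(\log n/\log\log n)$ for non-adaptive decoders.*

In the other direction, we reduce the overhead in the constructions of [OP15, BBG+20] to nearly a single logarithm, at a polylogarithmic cost in length.

**Proposition 1.2.** *For every $\delta_1>0$ there is $\delta>0$ with the following property. Suppose a binary code of length $M$ has a $q_1$-query decoder that succeeds with probability $1/2+\varepsilon$ after any $\delta_1M$ bit flips. Then the same messages have a code of length $M(\log M)^{O(1)}$ that tolerates a fraction $\delta$ of insertions and deletions. Its decoder makes $q_1\log M\,(\log\log M)^{O(1)}$ queries and succeeds with probability $1/2+\varepsilon-o(1)$ as $M\to\infty$.*

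Reed–Muller codes concatenated with a good binary code have both $q_1$ and $\log M$ of order at most $\log n\log\log n$ [Yek12]. Hence, for small fixed $\delta$ and $\varepsilon=1/4$, the least possible number of queries $q^*(n)$ satisfies
$$c\,(\log n)^{1/2}\le q^*(n)\le(\log n)^{2+o(1)},$$
whether or not insertions are allowed. We do not determine the exponent.

The lower bound improves when the code is not extremely long.

**Theorem 1.3.** *Every $(q,\delta,\varepsilon)$-code of length $m$ satisfies*
$$n\le 2^q\varepsilon^{-4}\Big(C\delta^{-1}(\log m)^2\big(q+\log(1/\varepsilon)\big)\Big)^{1+\log_2q}.$$
*If the decoder is non-adaptive, then*
$$n\le\varepsilon^{-2}\Big(C\delta^{-1}(\log m)^2\log(q/\varepsilon)\Big)^{1+\log_2q}.$$
*Both bounds also hold for codes with a private key.*

Thus $q\ge(1-o(1))\log_2n$ whenever $\log\log m=o(\log n/\log\log n)$. At polynomial length, a non-adaptive decoder needs $n^{\Omega(1/\log\log n)}$ queries, so adaptivity is necessary for polylogarithmic decoding at that length.

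**Remark 1.4.** With a private key, one query suffices against bit flips: permute the message at random and add a one-time pad, as in [OPS07]. The conversion in Proposition 1.2 does not use the key. The optimal number of queries for private-key codes of polynomial length is therefore $(\log n)^{1+o(1)}$.

Our approach resembles the argument of Holden and Lyons [HL20] for trace reconstruction. (See [Ope26] for much stronger recent bounds on that problem.) They hide a defect in a string in two stages. Deletions first blur its location. A substitute for it is then found among ordinary random blocks, selected by a theorem of Liggett [Lig02] so that the selection does not bias the rest. Here a cluster of queries plays the part of the defect. We blur its location and find a substitute in a pool that was prepared without knowing $i$.

Several ideas are borrowed. Compressing the message is the strategy of [KT00, BCG+21, Gup24]. Random shifts or deletions at many scales appear in [AKO10, BCG+21], and Gupta handles arbitrary lengths by concentrating on a few significant scales. We also use heavy paths [ST83], a count like that for universal trees [JL17], entropy increments across scales as in [GHL21], and multiplicative weights as in [HR10].

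**Notation 1.5.** Logarithms are natural unless a base is shown, and $C$ denotes absolute constants. Put $L:=\lceil\log_2m\rceil$ and $R:=\lfloor\log_2q\rfloor$. We index codewords from $0$ and view $\mathbf c$ as the $2^L$-periodic function on $\mathbb R$ with $c(t)=c_{\lfloor t\rfloor}$ on $[0,m)$ and $c(t)=0$ on $[m,2^L)$. We write $\operatorname{avg}_t$ for the average over one period. For an integer $k\le L$, the *cell* $J_k(t)$ of *level* $k$ is the interval $[j2^k,(j+1)2^k)$, $j\in\mathbb Z$, that contains $t$.

Sections 2, 3, and 4 prove Theorem 1.1, Proposition 1.2, and Theorem 1.3, respectively. Two elementary inequalities are in the appendix.

### 1.2. The local decoding problem

Let $\delta,\varepsilon\in(0,1/2]$, $q\ge1$, and $m\ge2$. A *$(q,\delta,\varepsilon)$-code* consists of a map $\mathbf x\mapsto\mathbf c$ from $\{0,1\}^n$ to $\{0,1\}^m$ and a randomized decoder. The decoder receives $i$ and the length of a string $\mathbf y$, and queries $q$ positions of $\mathbf y$, with repetitions allowed. For all $\mathbf x$ and $i$, and every subsequence $\mathbf y$ of $\mathbf c$ of length at least $(1-\delta)m$, it must output $x_i$ with probability at least $1/2+\varepsilon$. It is *non-adaptive* if it chooses all positions before seeing any answer.

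In a code with a *private key*, the encoder and decoder share a random key. The adversary sees $\mathbf x$ and $\mathbf c$ but not the key, and the success probability is averaged over the key.

Our lower bounds use only strings $\mathbf y$ of length $m':=\lceil(1-\delta)m\rceil$.

## 2. Lower bound: Proof of Theorem 1.1

Here is the plan. Any $q$ queries can be arranged in a tree of depth at most $R$, in which each child leads a cluster at most half the size of its parent's. To each location in the codeword we attach a *state* of rank $r$. It suffices to simulate the answers to any cluster of fewer than $2^{r+1}$ queries led from there.

Suppose that these states have entropy at most $U$. Their local distribution then changes appreciably at only about $U$ scales, however long the codeword is. We spend the deletions on those scales, blurring each by a relative amount of about $1/U$. At any other scale, the exact location of a cluster is immaterial.

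A state of the next rank must therefore describe about $U^2$ nearby distributions. Storing a sample from each would cost $U^3$, but describing each as a correction to a coarser one costs about $U^2$ in total. Squaring $R$ times produces an exponent linear in $q$. The outcome is the following lemma.

**Lemma 2.1.** *For a $(q,\delta,\varepsilon)$-code with a non-adaptive decoder, there are $B\le(q/(\varepsilon\delta))^{Cq}$ and a randomized function of $\mathbf x$ with at most $(nB)^B$ values, from which each $x_i$ can be guessed with probability at least $1/2+\varepsilon/2$.*

*Proof of Theorem 1.1.* In the non-adaptive case, Lemmas 2.1 and A.1 give $n\le2\varepsilon^{-2}B\log(nB)\le2\varepsilon^{-2}B\sqrt{nB}$. Hence $n\le4\varepsilon^{-4}B^3$.

For an adaptive decoder we use a reduction from [KT00]. Guess the $q$ answers uniformly and make the queries that this guess dictates. Return the decoder's output if the guess was right, and a fair coin otherwise. This gives a non-adaptive $(q,\delta,\varepsilon2^{-q})$-code. ∎

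The proof of Lemma 2.1 needs a deletion process, a tree structure on the queries, and an economical way to describe local distributions.

**The deletion process.** Let $w_0,\dots,w_L\ge0$ have sum at most $\delta/3$. A *block of level $k$* is a dyadic interval of $2^k$ integers in $[0,2^L)$. Give each such block an independent *shift*, uniform on $[0,w_k2^k]$. Let $s_k(p)$ be the shift of the level-$k$ block containing $p$. For $p$ with binary expansion $\sum_kp_k2^k$, put
$$\psi(p):=\sum_{k<L}p_k2^k(1+w_0+\dots+w_k),\qquad \phi(p):=\psi(p)+\sum_{k\le L}s_k(p).$$

**Lemma 2.2.** *The string $\mathbf y:=\big(c(\phi(p))\big)_{0\le p<m'}$ is always a subsequence of $\mathbf c$.*

*Proof.* Let $k$ be the highest digit in which $p$ and $p+1$ differ. Direct calculation gives $\psi(p+1)-\psi(p)=1+\sum_{j\le k}w_j2^j$. The two positions share their shifts above level $k$, so $\phi(p+1)\ge\phi(p)+1$. For $p<m'$ we have $p<(1-\delta)m$, whence $0\le\phi(p)\le p+\frac\delta3(m+2^L)<m$. ∎

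**The query tree.** Let $Q\subset[0,m')$ be a nonempty set of integers. Define the *leader* of each block meeting $Q$ recursively. A block of level $0$ is led by its only point. A larger block has the same leader as the half containing more of $Q$, with ties going to the left.

For $p\in Q$, let $k(p)$ be the level of the largest block led by $p$, and let $Q_p$ be the set of queries in that block. The *root* is the query with $k(p)=L$. The *parent* of any other query $v$ is the leader of the block of level $k(v)+1$ containing $v$. The following facts are immediate.

- The set $Q_p$ is the disjoint union of $\{p\}$ and the sets $Q_v$ over the children $v$ of $p$.
- These children have distinct levels $k(v)<k(p)$, and $|Q_v|\le|Q_p|/2$.
- The shifts $s_j(p)$, for $p\in Q$ and $j\le k(p)$, are independent.

If $v$ is a child of $p$ and $k=k(v)$, then
$$\phi(v)-\phi(p)=\psi(v)-\psi(p)+\sum_{j\le k}\big(s_j(v)-s_j(p)\big).\tag{2.1}$$
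Since $\sum_jw_j\le1/6$,
$$|\psi(v)-\psi(p)|\le\tfrac73\,2^k,\qquad|\phi(v)-\phi(p)|\le3\cdot2^k.\tag{2.2}$$

**Describing local distributions.** Let $z:\mathbb R\to\mathcal Z$ be a $2^L$-periodic step function with $\log|\mathcal Z|\le U$. For a cell $J$, let $\mu_J$ be the law of $z$ at a uniform point of $J$. Fix $\eta\in(0,1)$ and a family of *tests* $f:\mathcal Z\to[0,1]$. To *correct* a probability measure $\nu$ by $f$ is to replace it with $\nu e^{\eta f}/\nu(e^{\eta f})$.

Let $\Lambda$ be a finite set of levels with maximum $L$. We assign measures $\nu_J$ to the cells at these levels, periodically and from the top down. For each $J$, start from the measure of the enclosing cell at the next higher level of $\Lambda$, or from the uniform measure if $J$ has level $L$. As long as some test has $\mu_J(f)-\nu(f)>\eta$, correct by such a test. Call the result $\nu_J$.

**Lemma 2.3.** *This procedure terminates. The total number of corrections made at cells containing $t$ has average at most $2U/\eta^2$.*

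*Proof.* Let $\nu^t$ be the measure currently assigned to the point $t$, and consider $\operatorname{avg}_t\log\big(1/\nu^t(z(t))\big)$. This quantity is nonnegative, is initially at most $U$, and does not change when we pass to a lower level. By Hoeffding's lemma, a correction at $J$ lowers the mean of the integrand on $J$ by
$$\eta\mu_J(f)-\log\nu(e^{\eta f})\ge\eta\big(\mu_J(f)-\nu(f)\big)-\eta^2/8\ge\eta^2/2.\qquad∎$$

*Proof of Lemma 2.1.* Put $a:=\lceil3\log_2(C_0q/(\varepsilon\delta))\rceil$ and $\eta:=2^{-a}$. A large absolute constant $C_0$ makes $\eta aq^2/(\varepsilon\delta)$ as small as we need, and we use this to absorb factors into powers of $\eta$. Define
$$U_0:=1,\qquad U_{r+1}:=2^{2^{r+1}}\eta^{-12}U_r^2,\qquad 2^{g_r}:=\eta^{-7}U_r,\qquad P:=20aq.$$
For $r\le R$ we have
$$\log_2U_r=r2^r+12a(2^r-1)\le13aq,\qquad g_r\le P.\tag{2.3}$$

**(I) Checkpoints.** This step removes the dependence on $m$. For each $i$, consider the probability that the decoder's query tree has a non-root vertex of level $k$. Let $\pi(k)$ be the sum of these probabilities over $i$, so that $\sum_k\pi(k)\le nq$.

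Put $\tau:=\eta^4/U_R$. Scan the levels upward, and declare a level to be a *checkpoint* when the mass accumulated since the previous checkpoint exceeds $\tau$. Make $0$ and $L$ checkpoints as well. There are at most $2+nq/\tau$ checkpoints, and any interval of levels without one has $\pi$-mass at most $\tau$. The checkpoints do not depend on the message.

**(II) States.** Fix a codeword. For $r=0,\dots,R$ we construct:

- a set $\mathcal Z_r$ of *states of rank $r$*, with $\log|\mathcal Z_r|\le U_r$;
- a periodic step function $z_r:\mathbb R\to\mathcal Z_r$;
- a set $\Theta_r$ of checkpoints, and a set of *slots of rank $r$*.

Each state of rank $r$ will determine a bit. For every slot of rank $r'<r$, it will also determine a probability measure on $\mathcal Z_{r'}$, called the *content* of that slot. We start with $\mathcal Z_0:=\{0,1\}$ and $z_0:=c$.

Given $z_r$, write $\mu^r_J$ for its law on $J$, and let $H_r(k)$ be the average over $t$ of the entropy of $\mu^r_{J_k(t)}$. This is nondecreasing in $k$ and lies in $[0,U_r]$. Group the checkpoints by the value of $\lfloor H_r(k)/\eta^2\rfloor$. Let $\Theta_r$ consist of the first and last member of every group, together with $\Theta_{r-1}$ if $r>0$. Then $0,L\in\Theta_r$ and $|\Theta_r|\le\eta^{-3}U_r$.

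Suppose that $\theta<\theta'$ are consecutive in $\Theta_r$ and some check l point lies strictly between them. The group of that checkpoint extends at least from $\theta$ to $\theta'$, so $H_r(\theta')-H_r(\theta)\le\eta^2$. This difference is the average relative entropy of $\mu^r_{J_\theta(t)}$ with respect to $\mu^r_{J_{\theta'}(t)}$. Pinsker's inequality gives
$$\operatorname{avg}_t\,d_{\rm TV}\big(\mu^r_{J_\theta(t)},\mu^r_{J_{\theta'}(t)}\big)\le\eta.\tag{2.4}$$

Let $N_r$ be the set of levels in $[0,L]$ within distance $P$ of $\Theta_r$. Put
$$\Lambda_r:=\Theta_r\cup(N_r-g_r),\qquad D_r:=3\cdot2^{g_r},$$
so that $|\Lambda_r|\le\eta^{-4}U_r$. A slot of rank $r$ is a triple $(r,k,j)$ with $k\in\Lambda_r$, $j\in\mathbb Z$, and $|j|\le D_r$. Seen from $t$, it refers to the cell $J_k(t)+j2^k$.

A *plan* of rank $r$ is a rooted tree $T$ with fewer than $2^{r+1}$ vertices. Its root has rank $r$. Every other vertex is labelled by a slot and has the rank of that slot, which must be less than its parent's rank.

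To run $T$ from $z\in\mathcal Z_r$, give the root the state $z$. Every other vertex independently draws its state from the content of its slot in its parent's state. Let $K_T(z)$ be the joint law of the bits of all these states.

Apply Lemma 2.3 to $z_r$ and $\Lambda_r$, with the tests $z\mapsto K_T(z)(A)$ for all plans $T$ of rank $r$ and all $A\subset\{0,1\}^T$. The resulting measures satisfy $d_{\rm TV}(\mu^r_JK_T,\nu_JK_T)\le\eta$ for all such $T$. Define $z_{r+1}(t)$ to be the following record.

1. The state $z_r(t)$.
2. For each two consecutive levels of $\Lambda_r$, the containment relation between the cells to which their slots refer, as seen from $t$.
3. The ordered list of corrections made at the cells of all slots of rank $r$, each given as a slot and a test. If there are more than $14\eta^{-10}U_r^2$ corrections, we store the empty list instead.

The contents of the rank-$r$ slots are obtained by replaying these corrections from the top down. By Lemma 2.3, the average length of the full list is at most $(2D_r+1)\cdot2U_r/\eta^2\le14\eta^{-9}U_r^2$. So the contents equal the corresponding $\nu_J$ for all but a fraction $\eta$ of the points $t$. Consequently, if $\nu^t$ is the content of slot $(r,k,j)$ in $z_{r+1}(t)$, then for every plan $T$ of rank $r$,
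$$\operatorname{avg}_t\,d_{\rm TV}\big(\mu^r_{J_k(t)+j2^k}K_T,\ \nu^tK_T\big)\le2\eta.\tag{2.5}$$

Let $\mathcal Z_{r+1}$ be the set of all records of this format, whether or not they occur. Each containment relation is a map of $\{-D_r,\dots,D_r\}$ to itself that fixes $0$ and has increments in $\{0,1\}$, so it takes $2D_r$ bits. By (2.3), the logarithm of the number of slots is at most $Caq$, and that of the number of plans is at most $Caq^2$. An entry in the list therefore takes at most $2^{2^{r+1}}/\eta$ bits. Altogether,
$$\log|\mathcal Z_{r+1}|\le U_r+6\eta^{-11}U_r^2+14\cdot2^{2^{r+1}}\eta^{-11}U_r^2\le U_{r+1}.$$

This completes the construction. The sets $\mathcal Z_r$, the slots, and the kernels $K_T$ depend on the codeword only through $\Theta:=(\Theta_0,\dots,\Theta_R)$.

**(III) Choice of deletions.** Put $\omega_r:=2^{-g_r}/\eta=\eta^6/U_r$. Take $w_L:=\delta/6$ and
$$w_k:=\sum_{r\le R}\omega_r\mathbf 1\big[\operatorname{dist}(k,\Theta_r)\le P+1\big]\qquad(k<L).$$
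The sum of the weights is at most $\delta/6+(R+1)(2P+3)\eta^3\le\delta/3$, so Lemma 2.2 applies.

Call a level *exceptional* if it lies strictly between an element of $\Theta_R$ and the next checkpoint. For each $i$, the query tree has a vertex of exceptional level with probability at most $|\Theta_R|\tau\le\eta$.

**(IV) Simulation.** Fix a query set $Q$ with no such vertex. Give the root rank $R$, and any other query $p$ the rank $r(p):=\lfloor\log_2|Q_p|\rfloor$. Ranks decrease strictly from parent to child.

Write $\mathbf s_p:=(s_j(p))_{j<k(p)}$. Let $G_p(t,\mathbf s_p)$ be the conditional law, given $\mathbf s_p$, of
$$\big(c(t+\phi(v)-\phi(p))\big)_{v\in Q_p}.$$
We claim that there is a random plan $T_p$ of rank $r(p)$ on the subtree $Q_p$ with two properties.

**(a)** Its conditional law given $\mathbf s_p$ is determined by $Q$, $\Theta$, and those $s_j(p)$ for which $[j,k(p))$ meets $N_{r(p)}$.

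**(b)** With $\widehat G_p(t,\mathbf s_p):=\mathbf E\big[K_{T_p}(z_{r(p)}(t))\mid\mathbf s_p\big]$,
$$\mathbf E\operatorname{avg}_t\,d_{\rm TV}\big(G_p(t,\mathbf s_p),\widehat G_p(t,\mathbf s_p)\big)\le6\eta\,(|Q_p|-1).$$

We argue by induction, the case of a leaf being trivial. Given $\mathbf s_p$, the clusters of different children use independent shifts. Thus $G_p(t,\mathbf s_p)$ is the product of the point mass at $c(t)$ and, for each child $v$, the law
$$\mathbf E\big[G_v(t+\Delta,\mathbf s_v)\mid\mathbf s_p\big],\qquad\Delta:=\phi(v)-\phi(p).$$
We approximate these factors separately. Errors are measured as in (b), so they add.

Fix a child $v$, and put $k:=k(v)$ and $r:=r(v)$. By induction and periodicity, replacing $G_v$ by $\widehat G_v$ costs at most $6\eta(|Q_v|-1)$. It remains to replace $z_r(t+\Delta)$ by a state drawn from a slot of $z_{r(p)}(t)$. There are two cases.

*Suppose $k\in N_r$.* Condition on $\mathbf s_p$, $\mathbf s_v$, and $T_v$, leaving $s_k(v)$ random. By (2.1) and (2.2), $\Delta$ is then uniform on a subinterval of $[-3\cdot2^k,3\cdot2^k]$ of length at least $\omega_r2^k=2^{k-g_r}/\eta$.

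By Lemma A.2, at cost $2\eta$ we may replace $t+\Delta$ by a uniform point of $J_{k-g_r}(t)+j2^{k-g_r}$. Here $j$ is random, $|j|\le D_r$, and the law of $j$ does not depend on $t$. By (2.5), drawing the state from slot $(r,k-g_r,j)$ instead costs a further $2\eta$. Label $v$ with this slot and attach $T_v$ below it. By (2.1), this choice uses $\mathbf s_p$ only at levels up to $k$, and $k\in N_r\subset N_{r(p)}$.

*Suppose $k\notin N_r$.* There are consecutive $\theta,\theta'\in\Theta_r$ with $\theta+P<k<\theta'-P$. Since $k$ is not exceptional, (2.4) holds for this pair.

Put $l:=\theta+P+1\le k$. The interval $[l,k)$ does not meet $N_r$, so by (a), the law of $T_v$ does not depend on $s_l(v)$. Condition on $\mathbf s_p$, on $T_v$, and on all $s_{l'}(v)$ with $l'\le k$ and $l'\neq l$. Then $\Delta$ is uniform on an interval of length at least $\omega_r2^l\ge2^\theta/\eta$. We replace the law of $z_r(t+\Delta)$ successively by:

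- $\mu^r_{J_\theta(t+j2^\theta)}$ for a random $j$ with $|j|2^\theta\le3\cdot2^k$, at cost $2\eta$ by Lemma A.2;
- $\mu^r_{J_{\theta'}(t+j2^\theta)}$, at cost $\eta$ by (2.4);
- $\mu^r_{J_{\theta'}(t)}$, at cost $3\cdot2^{k-\theta'}\le\eta$;
- the content of slot $(r,\theta',0)$, at cost $2\eta$ after running $T_v$, by (2.5).

Label $v$ with this slot and attach $T_v$ below it. This choice does not use $\mathbf s_p$.

In both cases the child $v$ costs at most $6\eta|Q_v|$ in all. Make the choices for different children independently given $\mathbf s_p$. The resulting plan $T_p$ satisfies (a) and (b).

**(V) The summary.** Our randomized function of $\mathbf x$ consists of $\Theta$ and one independent sample from $\mu^R_J$ for each of the $1/\eta$ cells $J$ of level $L-a$ in a period. The logarithm of the number of its values is at most
$$(R+1)\eta^{-3}U_R\log(3+nq/\tau)+U_R/\eta\le B\log(nB),$$
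where $B:=\eta^{-5}U_R\le2^{18aq}\le(q/(\varepsilon\delta))^{Cq}$.

To guess $x_i$, sample the decoder's coins, which determine $Q$. Let $p$ be the root. Given $\mathbf s_p$, the position $\phi(p)$ is uniform on an interval of length $\delta2^L/6$, and the true law of the answers is the average of $G_p(t,\mathbf s_p)$ over this interval.

If $Q$ has no exceptional level, then by (b), replacing $G_p$ by $\widehat G_p$ costs at most $36q\eta/\delta$. By Lemma A.2, replacing the interval by a random cell of level $L-a$ costs at most $12\eta/\delta$.

The resulting law can be sampled from the summary alone. Draw $\mathbf s_p$, $T_p$, and the cell, and run $T_p$ from the state stored for that cell. Given these simulated answers, the decoder is correct with probability at least $1/2+\varepsilon-\eta-48q\eta/\delta\ge1/2+\varepsilon/2$. ∎

## 3. Upper bound: Proof of Proposition 1.2

As in [OP15], we attach an address to each bit and locate a desired address by binary search. The saving comes from making the addresses themselves locally decodable, so that each step of the search reads only a few digits.

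We use the following consequence of [OP15, BBG+20], applied to Reed–Muller codes. There is $\delta_0>0$ such that $(\ell+1)$-bit messages have a binary code $E$ of length $N=\ell^{O(1)}$ whose bits can be decoded with probability $2/3$ by $(\log\ell)^{O(1)}$ queries, after any $\delta_0N$ insertions and deletions. By repetition, we may take the error probability to be $\ell^{-10}$.

*Proof of Proposition 1.2.* Put $\ell:=\lceil\log_2M\rceil$. Replace each bit $h_u$, $0\le u<M$, of the given codeword by the string $0^{3N}1^{3N}E(u,h_u)$.

Cut the received word into corresponding pieces. Let piece $u$ start at position $A_u$ and have suffered $e_u$ edits, where $\sum_ue_u\le7\delta MN$. Choose $\gamma$ small in terms of $\delta_0$, then $\beta$ small in terms of $\gamma$ and $\delta_1$, and put $\delta:=\beta^2$. Call a position in piece $u$ *clean* if $e_u+\dots+e_{u+3}\le\gamma N$.

*Reading near a clean position $p$.* In the undamaged word, a window of length $6N$ starting at distance $d$ from the nearest start of a piece differs from $0^{3N}1^{3N}$ in at least $\min(d,N)$ places. This count depends only on the numbers of ones in the two halves of the window. Hence $\gamma N$ edits change it by $O(\gamma N)$.

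For starting points spaced $\lceil\gamma N\rceil$ apart in $[p,p+8N]$, estimate the count to within $\gamma N$ using $O(\log\ell)$ random queries, and take the minimizer. Except with probability $\ell^{-10}$, it is within $O(\gamma N)$ of $A_{u'}$ for some $u'\in\{u,u+1,u+2\}$. The $N$ bits following the window are then within $\delta_0N$ edits of $E(u',h_{u'})$. We can thus read any bit of $(u',h_{u'})$ with $(\log\ell)^{O(1)}$ queries.

*Finding an address.* Call $j$ *good* if $\beta M<j<(1-\beta)M$ and $\sum_{|u-j|\le d}e_u\le\beta dN$ for all $d\ge1$. By the Hardy–Littlewood maximal inequality, the fraction of indices that are not good is $O(\beta+\delta/\beta)$, which is at most $\delta_1/2$.

For good $j$, we maintain a position $p$ with $|p-A_j|\le7N2^k$. Initially $p=7Nj$ and $k=\lceil\log_2(\delta M)\rceil$.

Suppose $k>10$. A uniform position in $[p,p+7N2^{k-5}]$ is clean with probability $1-O(\beta/\gamma)\ge9/10$. In that case, reading there reaches an address $u'$ with
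$$|p-A_j-7N(u'-j)|\le7N\big(2^{k-5}+3+\beta2^k\big).$$
In particular $|u'-j|<2^{k+1}$, so binary digits $k-5,\dots,k+2$ of $u'$ determine $u'-j$ to within $2^{k-5}$.

Let $d$ be the median of $O(\log\ell)$ independent estimates of this kind. Except with probability $\ell^{-5}$, we have $|p-7Nd-A_j|\le7N2^{k-1}$. Replace $(p,k)$ by $(p-7Nd,k-1)$.

When $k=10$, read the entire address and data bit near each multiple of $N$ within $7N2^{11}$ of $p$. These positions are all clean if $\beta$ is small. One of them lies between $3N$ and $4N$ before $A_j$, and it returns $(j,h_j)$. The whole search makes $\ell(\log\ell)^{O(1)}$ queries and fails with probability $o(1)$.

*Decoding.* Answer each distinct query of the given decoder by an independent search. These answers come from a random word which, by Markov's inequality, differs from $(h_u)$ in at most $\delta_1M$ places with probability $1-o(1)$. ∎

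## 4. Lower bound for shorter codes: Proof of Theorem 1.3

When $L$ is moderate, we can afford to blur every scale. Substitutes can then be selected from a pool so that they have exactly the right law. The probability of finding no substitute is exponentially small in the size of the pool, which lets us handle all $2^q$ branches of an adaptive decoder cheaply.

Use the deletion process of Section 2 with $w_k:=\omega:=\delta/(3L+3)$ for all $k$. It does not depend on the codeword.

**Lemma 4.1.** *Let $\zeta\in(0,1/2]$. There is a random list of*
$$S\le\big(C\delta^{-1}L^2\log(q/\zeta)\big)^{R+1}$$
*points, generated without reference to $\mathbf c$, with the following property. For each set $Q$ of at most $q$ queries there is a rule, also not involving $\mathbf c$, that either fails or selects a listed point for each $p\in Q$. It fails with probability at most $\zeta$. Conditional on success, the selected points have the law of $(\phi(p))_{p\in Q}$.*

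*Proof.* Put $b:=\lceil6\omega^{-1}\log(q/\zeta)\rceil$. Build a forest with $b$ roots of level $L$. A vertex of level $k$ and depth less than $R$ has $b$ children of each level in $\{0,\dots,k-1\}$. There are at most $((L+1)b)^{R+1}$ vertices.

Independently, give each vertex $u$ of level $k$ an offset $o_u$ uniform on $[-3\cdot2^k,3\cdot2^k]$, and shifts $s_{u,j}$ uniform on $[0,\omega2^j]$ for $0\le j<k$. If $u$ has parent $u^-$, its point is
$$t_u:=t_{u^-}+o_u+\sum_{j<k}s_{u,j}-\sum_{j\le k}s_{u^-,j}.$$
For a root, omit the terms involving $u^-$.

We embed the query tree of $Q$, whose depth is at most $R$, from the top down. Suppose $v$ has level $k$ and its parent $p$ has been embedded. Among the $b$ children of level $k$ of the image of $p$, choose the first whose offset lies in
$$\psi(v)-\psi(p)+[0,\omega2^k].$$
For the root, choose among the roots of the forest and omit $\psi(p)$. By (2.2), or by $\psi(v)\le\frac76 2^L$ for the root, this interval lies in the range of the offsets. Each choice therefore fails with probability $(1-\omega/6)^b\le\zeta/q$.

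Conditional on success, the chosen offsets are independent and uniform on their intervals, and the shifts are unaffected. Comparison with (2.1) completes the proof. ∎

*Proof of Theorem 1.3.* We summarize the codeword by its values at the listed points. The randomness of the lists, and the key if there is one, serve as side information in Lemma A.1.

For a non-adaptive decoder, take one list with $\zeta=\varepsilon/2$. Its $S$ bits let us run the decoder with success probability at least $1/2+\varepsilon/2$. Hence $n\le2\varepsilon^{-2}S$.

For an adaptive decoder, take $\zeta=\varepsilon2^{-q-1}$ and $N:=\lceil2^{q+2}/\varepsilon^2\rceil$ independent lists. Fix $i$, the message, the key, and the decoder's coins. Each answer sequence $h\in\{0,1\}^q$ determines a query set $Q_h$ and an output, which we record as a sign $\sigma_h$. Let $\rho_h$ be the probability of $h$ under the deletion process. The mean output is $\bar\sigma=\sum_h\sigma_h\rho_h$.

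For one list, let $I_h$ indicate that the selection for $Q_h$ succeeds and that the bits at the selected points agree with $h$. Then $\rho_h-\zeta\le\mathbf EI_h\le\rho_h$. Thus $Z:=\sum_h\sigma_hI_h$ satisfies
$$|\mathbf EZ-\bar\sigma|\le\varepsilon/2,\qquad\mathbf EZ^2\le2^q\sum_h\mathbf EI_h\le2^q.$$

The average $\bar Z$ over the $N$ lists therefore has $\mathbf E|\bar Z-\bar\sigma|\le\varepsilon$. Truncate $\bar Z$ to $[-1,1]$, and output a random sign with that mean. Its law is within $\varepsilon/2$ of that of the decoder's output, so it identifies $x_i$ with overall probability at least $1/2+\varepsilon/2$. Lemma A.1 gives $n\le2\varepsilon^{-2}NS$, which is the asserted bound. ∎

## Appendix A. Two elementary inequalities

The first is the standard bound for random access codes; compare [KT00].

**Lemma A.1.** *Let $\mathbf x$ be uniform on $\{0,1\}^n$, let $V$ be independent of $\mathbf x$, and let $W$ take at most $e^s$ values. If each $x_i$ can be guessed from $(V,W)$ with probability at least $1/2+\varepsilon/2$, then $n\le2s/\varepsilon^2$.*

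*Proof.* With $\mathsf h$ denoting binary entropy, independence and Fano's inequality give
$$s\ge I(\mathbf x;V,W)\ge\sum_iI(x_i;V,W)\ge n\big(\log2-\mathsf h(\tfrac12+\tfrac\varepsilon2)\big)\ge n\varepsilon^2/2.\qquad∎$$

**Lemma A.2.** *Let $I=[\alpha,\alpha+b)$ with $b\ge2^k$, and let $j$ be uniform among the integers with $j2^k\in I$. For every $t$, a uniform point of $t+I$ and a uniform point of $J_k(t)+j2^k$ have laws within total variation distance $2^{k+1}/b$.*

*Proof.* The union of these cells is an interval whose endpoints are each within $2^k$ of those of $t+I$. The distance between the two uniform laws is at most the length of the symmetric difference divided by $b$. ∎
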